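\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{re}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[A systolic inequality under a lower curvature bound]{The sharp systolic inequality on the two-sphere without an upper curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Babenko and Balacheff conjectured that, near the round metric, the length $\ell$ of the shortest closed geodesic on a two-sphere satisfies $\ell^2\le\pi\,\mathrm{Area}$. This is known under two-sided curvature pinching. We prove it under a lower bound alone: it holds as soon as the Gauss curvature is at least $1-\delta$ times its average, with $\delta>0$ universal, and equality characterizes Zoll metrics. The difficulty is that concentrated curvature can fold the Birkhoff return map, which then has no generating function. We construct a substitute by counting intersections of geodesics. The error in this count is dominated by an excess of length that the concentrated curvature itself creates.
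\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a smooth Riemannian metric on $S^2$. Denote by $K$ its Gauss curvature, by $A$ its area, and by $\ell$ the length of its shortest nonconstant closed geodesic. Croke \cite{Cr} showed that the systolic ratio $\ell^2/A$ is bounded, and Rotman \cite{Ro} obtained the bound $32$. The ratio equals $\pi$ for the round metric. It also equals $\pi$ for every \emph{Zoll metric}, that is, every metric whose geodesics are all closed and of the same length. The round metric is not a global maximizer, since smoothings of the Calabi--Croke sphere, a doubled flat equilateral triangle, have ratio close to $2\sqrt3$. Babenko and Balacheff conjectured that it is a local one \cite{Ba}; that is, that
\begin{equation}\label{sys}
\ell^2\le\pi A
\end{equation}
for all nearby metrics.

The content of this conjecture depends on the meaning of ``nearby'', and there are two natural regimes.
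\begin{itemize}
\item When the curvature is controlled from both sides, the conjecture was proved by Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS1}. Their result has been extended to neighborhoods of Zoll contact forms in the $C^3$ and $C^2$ topologies \cite{ABHS2,AB,ABE}.
\item When the curvature is only bounded from below, as in comparison geometry, closeness is measured by the area or by the Gromov--Hausdorff distance. Toponogov's theorem gives $\ell\le2\pi$ if $K\ge1$, and M\'aximo and Stufflebeam \cite{MS} proved a qualitative stability theorem for this bound. Inequality \eqref{sys} holds for spheres of revolution \cite{ABHS3}. Without symmetry it has, to our knowledge, remained open in this regime. Proving it is the purpose of this paper.
\end{itemize}
The closest earlier result is the following.

\begin{theorem}[Pinched spheres \cite{ABHS1}]\label{pinched}
If $K>0$ and $\min K/\max K>(4+\sqrt7)/8$, then \eqref{sys} holds, with equality exactly for Zoll metrics.
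\end{theorem}

Its proof studies the return map of the geodesic flow to the Birkhoff annulus of a shortest closed geodesic. Pinching makes this map monotone, so that it has a generating function. The minimum of that function is detected by a closed geodesic, and $\pi A-\ell^2$ is an integral of it against a positive measure. An upper curvature bound is indispensable for monotonicity. A small region of large curvature acts as a strong lens and creates conjugate points at arbitrarily short distances, and no smallness of its total curvature prevents this. Our main result is that the inequality survives.

\begin{theorem}[One-sided systolic inequality]\label{main}
There is $\delta_0>0$ such that every smooth metric on $S^2$ with
\[
A\cdot\min K\ge4\pi-\delta_0
\]
satisfies $\ell^2\le\pi A$. Equality holds if and only if the metric is Zoll.
\end{theorem}

The hypothesis allows $\max K/\min K$ to be arbitrarily large. For example, it is met by smoothings, with $K\ge1$, of spherical polyhedra having any number of vertices and small total angle defect. The theorem gives local maximality in the Gromov--Hausdorff sense, as well as a sharp quantitative form of the stability of Toponogov's bound.

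\begin{coro}[Gromov--Hausdorff neighborhoods and long geodesics]\label{cor}
There is $\delta_1>0$ such that the conclusion of Theorem \ref{main} holds in each of the following cases:
\begin{enumerate}
\item $K\ge1-\delta_1$, and $(S^2,g)$ is within Gromov--Hausdorff distance $\delta_1$ of the unit sphere;
\item $K\ge1$ and $\ell\ge2\pi-\delta_1$.
\end{enumerate}
In the second case $4\pi-A\le4(2\pi-\ell)$, and the constant $4$ is optimal.
\end{coro}

\begin{re}
The constant $\delta_0$ comes from a compactness argument and is not explicit, so Theorem \ref{main} does not recover the numerical range in Theorem \ref{pinched}. We also do not decide whether \eqref{sys} holds near the round sphere under the weaker condition $K\ge0$.
\end{re}

We keep the Birkhoff annulus of \cite{ABHS1}. Three new ingredients take the place of monotonicity.
\begin{itemize}
\item An exact formula $2\pi A-2\ell^2=\int W+\int\Psi$, valid whether or not the return map folds. Here $W$ measures by how much a geodesic, closed up after one turn, is longer than $\ell$. The function $\Psi$ is defined by a signed count of geodesics. For monotone maps this reduces to the formula for the Calabi invariant in \cite{ABHS1}.
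\item An \emph{a priori} estimate: an almost closed geodesic whose length is close to $\ell$ has little excess curvature in any tube around it. Thus the lower curvature bound supplies, at the relevant scale, the upper bound that was not assumed.
\item Crofton's formula, which identifies $W-\Psi$ with the measure of unexpected intersections. By the \emph{a priori} estimate these occur at angles $o(\sqrt W)$, so their measure is $o(W)$.
\end{itemize}
The count of intersections is akin to the description of the Calabi invariant as an average winding number, due to Fathi; see \cite{GG}. The \emph{a priori} estimate combines Birkhoff's minimax principle with a localized form of the Fiala--Hartman estimates for parallel curves \cite{Ha}.

Section \ref{s:2} sets up coordinates and proves the \emph{a priori} estimate. Section \ref{s:3} contains the proofs of Theorem \ref{main} and Corollary \ref{cor}.

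\section{Almost round spheres and \emph{a priori} estimates}\label{s:2}

After rescaling we may assume $K\ge1$. The \emph{excess curvature}
\[
\mu=(K-1)\,dA
\]
is then a nonnegative measure of total mass $4\pi-A$. It suffices to take an arbitrary sequence of metrics with $K\ge1$ and $A\to4\pi$, and to prove the conclusion for all large indices. We suppress the index and write $M=(S^2,g)$. The symbol $o(1)$ denotes a quantity that tends to zero along the sequence, uniformly in all other choices, and $C$ denotes an absolute constant. Geodesics have unit speed, and $N_r(X)$ is the closed $r$-neighborhood of $X$.

We use three classical facts.
\begin{itemize}
\item[(B)] (Birkhoff \cite{Bi}.) If a continuous family of closed rectifiable curves, beginning and ending with point curves, defines a map $S^2\to M$ of degree $\pm1$, then the supremum of their lengths is at least $\ell$.
\item[(T)] (Toponogov \cite[Theorem 2.2]{CE}.) Suppose that two geodesics of length at most $\pi$ leave a point, and one of them is minimizing. Then the distance between their endpoints is at most that for the same hinge on the unit sphere.
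\item[(S)] (Second variation.) Let $f$ be the distance from a geodesic arc or a closed geodesic. Consider a second geodesic, disjoint from the first, none of whose points has an endpoint of the first as a nearest point. Along it $f\le\pi/2$, and $h=\sin f$ satisfies $h''+h\le0$ in the barrier sense. In particular, if it leaves the first geodesic at an angle $\theta$, then $h(t)\le\sin\theta\sin t$ until it returns.
\end{itemize}

The first lemma is a variant of the differentiable sphere theorem of \cite{OSY}. We include a proof because we need control of the tangents of all geodesics.

\begin{lemma}[Round coordinates]\label{coord}
One can identify $M$ with the unit sphere $(S^2,g_0)\subset\R^3$ by a diffeomorphism so that $g=(1+o(1))g_0$ as quadratic forms, and so that every geodesic of length at most $10$ is $o(1)$-close in $C^1$ to a unit speed arc of a great circle.
\end{lemma}

\begin{proof}
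By \cite{Co1}, $K\ge1$ and $A\to4\pi$ imply that $M$ converges to the unit sphere in the Gromov--Hausdorff sense. Choose points $p_i^\pm\in M$ converging to $\pm e_i$, $i=1,2,3$. The functions $\cos d(p_i^\pm,\cdot)$ satisfy $h''+h\ge0$ along geodesics. By Greene--Wu smoothing \cite{GW}, they are uniformly $o(1)$-close to smooth functions $h_i^\pm$ with $|\nabla h_i^\pm|\le2$ and $\operatorname{Hess}h_i^\pm+h_i^\pm g\ge-o(1)g$. Put $H=(h_1^+,h_2^+,h_3^+)$. Then $|H|=1+o(1)$ and $h_i^-=-h_i^++o(1)$, and $H/|H|$ is a Gromov--Hausdorff approximation.

Take any geodesics $c:[-1,11]\to M$ along the sequence. A subsequence of $H\circ c$ converges uniformly to a curve $u$. The components of both $u$ and $-u$ satisfy $h''+h\ge0$, so $u''+u=0$. Uniformly semiconvex functions converging to a smooth limit also converge in $C^1$ on interior intervals. Hence $H\circ c\to u$ in $C^1[0,10]$.

Given $p$, choose $q_1,q_2$ so that $H(p),H(q_1),H(q_2)$ are orthonormal up to $o(1)$. Let $v_i$ be the direction of a minimizing geodesic from $p$ to $q_i$. The preceding paragraph gives $dH(v_i)=H(q_i)+o(1)$. Apply (T) to the pairs among $q_1$, $q_2$ and an almost antipode of $q_1$. It shows that the angle between $v_1$ and $v_2$ is $\pi/2+o(1)$. Thus the differential of $H/|H|$ is an isometry up to $o(1)$. This map is therefore a covering of $S^2$, hence a diffeomorphism, and both assertions follow.
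\end{proof}

Applying (B) to the round parallels gives $\ell\le2\pi+o(1)$. By Lemma \ref{coord}, a shortest closed geodesic is then $C^1$-close to a great circle traversed once. In particular it is simple, and $\ell=2\pi+o(1)$.

The next two lemmas show that geodesics which meet again too early enclose excess curvature.

\begin{lemma}[Convex polygons]\label{convex}
Let $Q$ be a disc bounded by two or three geodesic arcs, with interior angles less than $\pi$, and let $X$ be a vertex with angle $\alpha$. Suppose that every point of $Q$ is joined to $X$ inside $Q$ by a path of length at most $T\le\pi$. Then
\[
\operatorname{Area}(Q)\le\alpha(1-\cos T).
\]
Let moreover $c^+$ be an embedded geodesic arc whose intersection with $Q$ is a side ending at $X$. If no point of $Q$ has an endpoint of $c^+$ as a nearest point on $c^+$, then $Q\subset N_{2\alpha}(c^+)$.
\end{lemma}

\begin{proof}
Since $Q$ is locally convex, a shortest path in $Q$ from $X$ to an interior point is a geodesic that runs in the interior and has no conjugate point before its end. The Jacobian of $\exp_X$ along it, in polar coordinates, is at most $\sin t$. This gives the area bound. By (S), the distance $f$ from $c^+$ satisfies $\sin f\le\alpha$ along the same geodesic, so $f\le2\alpha$.
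\end{proof}

\begin{lemma}[Short digons]\label{digon}
Fix $d_0\in(0,1)$. Suppose that two geodesic arcs of length at most $\pi-d_0$ have the same endpoints and no other common point. Then they bound a disc $Q$ whose larger angle $\alpha$ is $o(1)$, and
\[
\mu(Q)\ge\Big(1-\cos\frac{d_0}2\Big)\alpha,\qquad Q\subset N_{2\alpha}(c^+),
\]
where $c^+$ is either side prolonged by $1/10$ at both ends.
\end{lemma}

\begin{proof}
By Lemma \ref{coord}, both arcs are graphs of slope $o(1)$ over the round segment joining their endpoints. Let $Q$ be the region between the graphs, with angles $\alpha'\le\alpha$. Lemma \ref{convex} applies at the vertex of angle $\alpha'$ with $T=\pi-d_0/2$, and gives the inclusion. By Gauss--Bonnet,
\[
\mu(Q)=\alpha+\alpha'-\operatorname{Area}(Q)\ge\alpha+\alpha'\cos T\ge(1+\cos T)\alpha.\qedhere
\]
\end{proof}

We call a closed curve \emph{admissible} if it consists of two geodesic arcs of lengths $2\pi/3+o(1)$ and $4\pi/3+o(1)$, meeting with exterior angles $p_0,p_1=o(1)$. The angles may vanish, so a shortest closed geodesic is admissible. The following is the main estimate of the paper.

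\begin{prop}[\emph{a priori} curvature--length estimate]\label{apriori}
Let $P$ be admissible and $w=\len P-\ell$. Then $w\ge0$, and
\begin{equation}\label{e:apriori}
|p_0|+|p_1|\le o(1)\sqrt w,\qquad \mu\big(N_r(P)\big)\le o(1)\,\big(r+\sqrt w\big)\quad\text{for all }r>0.
\end{equation}
\end{prop}

The idea is to tilt the curve as one rotates a great circle. Since $K\ge1$, tilting by an amount $b$ costs only a very small multiple of $b^2$ in length. Passing over curvature of mass $m$, on the other hand, saves about $mb$.

To state this precisely, let $\sigma:\R/L\Z\to M$ be a smooth closed unit speed curve that is $o(1)$-close in $C^1$ to the equator, traversed eastward, with $\sigma(0)$ at longitude $0$. We take $u\in[-L/2,L/2]$ as parameter. Let $\nu$ be the northward unit normal, let $k=\langle\nabla_{\sigma'}\sigma',\nu\rangle$, and put $k_\pm=\max(\pm k,0)$.

\begin{lemma}[Tilting]\label{tilt}
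Fix a sufficiently small $\e>0$. For $r\ge0$, let $m$ be the $\mu$-measure of the set of points of $N_r(\sigma)$ that lie north of $\sigma$ and have longitude in $[-\e,\e]$. Set
\[
\kappa=\int|k|,\qquad q=m+\int_{|u|\le\e}k_+,\qquad \kappa'=\int_{|u|\le\e}k_-+\int_{|u|>\e}|k|\,|\cos u| .
\]
If $0<b=o(1)$ and $b\ge20(r+\kappa)$, then for large indices
\begin{equation}\label{e:tilt}
L-\ell\ge(0.9\,q-\kappa'-C\e\kappa)\,b-C\e^3b^2-C\kappa^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: displaced curves.} Let $\eta$ be a smooth function on $\R/L\Z$ with $\|\eta\|_{C^2}\le1/100$. In the band of latitudes $[-1/10,1/10]$ define
\[
F(z)=\begin{cases}\ \ \min_u\,[\,d(z,\sigma(u))-\eta(u)\,],& z\text{ north of }\sigma,\\[2pt]
-\min_u\,[\,d(z,\sigma(u))+\eta(u)\,],& z\text{ south of }\sigma.\end{cases}
\]
Both formulas give $-\eta(u)$ at $\sigma(u)$, so $F$ is Lipschitz. Put $\theta=\arcsin\eta'$.

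Let $z$ be north of $\sigma$ and let $u$ realize the minimum. A minimizing geodesic from $\sigma(u)$ to $z$ does not meet $\sigma$ again. By the first variation formula, its initial direction is
\[
e(u)=-\sin\theta\,\sigma'+\cos\theta\,\nu .
\]
By Lemma \ref{coord} it arrives at $z$ heading almost north. The southern side is symmetric. Hence $F$ increases along meridians at rate at least $1/2$. Its zero set $\Gamma(\eta)$ is therefore a Lipschitz graph over the equator, and it depends continuously on $\eta$.

A point of $\Gamma(\eta)$ north of $\sigma$ has the form $Z(u)=\exp_{\sigma(u)}(\eta(u)e(u))$, where $u$ realizes the minimum. At such $u$ we have $|Z'(u)|=|j(\eta(u))|$, where $j$ is the normal Jacobi field
\[
j''+Kj=0,\qquad j(0)=\cos\theta,\qquad j'(0)=-(k+\theta').
\]
Minimality excludes focal points, so $j>0$ on $[0,\eta(u))$. Since $K\ge1$, variation of constants gives
\begin{equation}\label{speed}
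|Z'(u)|\le\cos\theta\cos\eta-\theta'\sin\eta+|k|\,|\eta| .
\end{equation}
The same bound holds south of $\sigma$. It also holds almost everywhere on $\{\eta=0\}$, where $Z=\sigma$. The right side is positive for every $u$. By the area formula, the part of $\Gamma(\eta)$ arising from a given set of parameters has length at most the integral of the right side over that set. An integration by parts gives
\begin{equation}\label{model}
\int(\cos\theta\cos\eta-\theta'\sin\eta)=\int(\cos\theta+\theta\eta')\cos\eta\le L+\tfrac12I(\eta)+C\|\eta\|_{C^1}^4,
\end{equation}
where $I(\eta)=\int(\eta'^2-\eta^2)$.

\emph{Step 2: the choice of $\eta$.} Let $\lambda=2\pi/L=1+o(1)$. Let $\zeta$ be a cutoff equal to $1$ on $[-3,3]$ and supported in $[-4,4]$, and put
\[
\varphi(u)=\cos\lambda u+\zeta(u/\e)(1-\cos\lambda u).
\]
Then $\varphi=1$ on $[-3\e,3\e]$ and $\|\varphi\|_{C^2}\le C$. The difference $\varphi-\cos\lambda u$ is $O(\e^2)$, and its squared $H^1$ norm is $O(\e^3)$.

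Fix a smooth $\psi_0\ge0$ on $\R/2\pi\Z$ that vanishes near $0$ and has $\int(\psi_0'^2-\psi_0^2)\le-2$. It exists because $\sin(u/2)$ on $[0,2\pi]$ gives the value $-3\pi/4$. Put $\psi(u)=\psi_0(\lambda u)$. For small $\e$ it vanishes on $[-4\e,4\e]$. We use
\[
\eta=b\varphi+\xi\psi,\qquad|\xi|\le\xi_0,
\]
where $\xi_0$ is a small absolute constant. The function $\cos\lambda u$ lies in the kernel of $I$ up to $o(1)$. Therefore $I(\eta)\le(C\e^3+o(1))b^2-(2-o(1))\xi^2$, and the right side of \eqref{model} is at most
\begin{equation}\label{model2}
L+C\e^3b^2-\tfrac12\xi^2 .
\end{equation}

\emph{Step 3: a shortcut.} Let $f$ be the distance from $\sigma$. Between the longitudes $-2\e$ and $2\e$, the curve $\Gamma(\eta)$ is the northern level curve $\{f=b\}$, independently of $\xi$. Let $z_1,z_2$ be the ends of this arc. Choose minimizing segments $n_i:[0,b]\to M$ from $\sigma$ to $z_i$, starting at $\sigma(u_i)$. Put $J=[u_1,u_2]$, so that $u_1=-2\e+o(1)$ and $u_2=2\e+o(1)$. Minimizing segments to $\sigma$ cannot cross one another. Hence the rest of $\Gamma(\eta)$ arises from parameters outside the interior of $J$.

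For $0\le\rho\le b$, let $\pi_\rho$ be a shortest path from $n_1(\rho)$ to $n_2(\rho)$ in the closed northern disc bounded by $\sigma$, and let $D(\rho)$ be its length. The function $D$ is Lipschitz. The level arc $\{f=\rho\}$ between these points arises from parameters in $J$, so \eqref{speed} with $\eta\equiv\rho$ gives
\begin{equation}\label{D0}
D(\rho)\le|J|+\kappa\rho .
\end{equation}
The path $\pi_\rho$ is $C^1$, is geodesic away from $\sigma$, and is tangent to $\sigma$ where it touches it. By Lemma \ref{coord} it is an eastward graph of slope $o(1)$.

At a point of $\pi_\rho$, choose a minimizing segment from $\sigma$. Let $\pi/2-\beta$ be the angle between its direction and the direction of $\pi_\rho$. Then $\beta=o(1)$, and $f'=\sin\beta$ almost everywhere along $\pi_\rho$. Consider two points, in this order, on a geodesic subarc of $\pi_\rho$, with angles $\beta,\beta'$ and with feet $\sigma(u),\sigma(u')$. Then $u\le u'$. Let $Q$ be the quadrilateral bounded by the subarc, the two segments and $\sigma|_{[u,u']}$. Gauss--Bonnet gives
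\begin{equation}\label{GB}
\beta-\beta'=\int_QK\,dA+\int_u^{u'}k\ \ge\ -\kappa .
\end{equation}
Take for the second point the first minimum point of $f$ on $\pi_\rho$. If it is not an endpoint, then $\beta'=0$ there, and so $f'\ge-\kappa$ before it. As $D(\rho)<1$, we conclude that
\[
f\ge\rho-\kappa\quad\text{on }\pi_\rho .
\]
In particular $\pi_\rho$ is a geodesic when $\rho>\kappa$.

For such $\rho$, let $Q_\rho$ be the quadrilateral below the whole of $\pi_\rho$. Since $f$ increases along meridians, $Q_\rho$ contains the northern points between $n_1$ and $n_2$ at which $f<\rho-\kappa$, apart possibly from those within longitude $o(1)$ of $n_1$ or $n_2$. Thus
\[
\operatorname{Area}(Q_\rho)\ge(1-o(1))|J|(\rho-\kappa),
\]
and $\mu(Q_\rho)\ge m$ if $\rho>r+\kappa$. Let $\beta_1,\beta_2$ be the angles at the two ends of $\pi_\rho$. The first variation formula and \eqref{GB} give, for almost every $\rho>\kappa$,
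\[
D'(\rho)\le\sin\beta_2-\sin\beta_1=-(1+o(1))\Big(\operatorname{Area}(Q_\rho)+\mu(Q_\rho)+\int_Jk\Big).
\]
Integrating from $\kappa$ to $b$ and using \eqref{D0}, we obtain
\[
D(b)\le|J|+\kappa^2-(1-o(1))\Big(\tfrac12|J|(b-\kappa)^2+q\,(b-r-\kappa)\Big)+(1+o(1))\,b\int_Jk_- .
\]
Since $b\ge20(r+\kappa)$, it follows that
\begin{equation}\label{D1}
D(b)-|J|\cos b\le\kappa^2+C\e\kappa b+o(1)b^2+b\int_Jk_--0.9\,qb .
\end{equation}

\emph{Step 4: the sweepout.} Let $\Gamma_\xi$ be $\Gamma(\eta)$ with the arc from $z_1$ to $z_2$ replaced by $\pi_b$. These curves are graphs over the equator and depend continuously on $\xi$. By \eqref{speed} and \eqref{model2},
\[
\len\Gamma_\xi\le L+C\e^3b^2-\tfrac12\xi^2-|J|\cos b+D(b)+\int_{u\notin J}|k|\,(b|\varphi|+C|\xi|).
\]
We insert \eqref{D1}, together with $C\kappa|\xi|\le\xi^2/4+C^2\kappa^2$ and
\[
\int_Jk_-+\int_{u\notin J}|k||\varphi|\le\kappa'+C\e\kappa .
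\]
This yields
\begin{equation}\label{family}
\len\Gamma_\xi\le L-\tfrac14\xi^2-(0.9\,q-\kappa'-C\e\kappa)\,b+C\e^3b^2+C\kappa^2 .
\end{equation}

The curve $\Gamma_{\xi_0}$ has length at most $2\pi-\xi_0^2/4+o(1)$, and its latitudes are at least $-o(1)$. Raise all its latitudes by the same amount, stopping at the pole. This contracts it to the north pole and increases its round length by at most $o(1)$. By Lemma \ref{coord}, all curves of this contraction are shorter than $\ell-\xi_0^2/8$. In the same way $\Gamma_{-\xi_0}$ contracts to the south pole. Together with the curves $\Gamma_\xi$ we obtain a sweepout of degree $\pm1$. By (B), $\ell\le\sup_\xi\len\Gamma_\xi$, and \eqref{e:tilt} follows from \eqref{family}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
By Lemma \ref{coord}, $P$ is $C^1$-close to a great circle, which we take as the equator. We apply Lemma \ref{tilt} to smooth curves obtained by rounding off the two corners inside arbitrarily small discs, and pass to the limit. In the limit $L=\len P$, and $k$ consists of two point masses $p_0,p_1$.

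If $p_0=p_1=0$, then $P$ is a closed geodesic and $w\ge0$. Otherwise suppose that $p=|p_0|\ge|p_1|$. Place the corner $p_0$ at $u=0$, and choose north to be the side toward which $P$ turns there. With $r=0$ we have $q=p$ and $\kappa\le2p$. Since the other corner is at $|u|=2\pi/3+o(1)$, we also have $\kappa'\le(\frac12+o(1))p$. For small $\e$, the choice $b=p/\e^2$ in \eqref{e:tilt} gives
\[
w\ge0.3\,p^2/\e^2-Cp^2/\e-Cp^2\ge p^2/\e .
\]
As $\e$ is arbitrary, this proves $w\ge0$ and $\kappa=|p_0|+|p_1|\le o(1)\sqrt w$.

Now let $m_0=\mu(N_r(P))$, and suppose that $m_0>\e r$ and $m_0>\kappa/\e^2$. Divide $N_r(P)$ into at most $8/\e$ pieces, according to the side of $P$ and to intervals of longitude of length $2\e$. After a rotation and possibly a reflection, the quantity $m$ in Lemma \ref{tilt} satisfies $m\ge\e m_0/8$. Hence $r\le8m/\e^2$ and $\kappa\le8\e m$. The choice $b=m\e^{-5/2}$ is allowed for small $\e$, because $m\le\mu(M)=o(1)$. It gives
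\[
w\ge0.8\,m^2\e^{-5/2}-Cm^2\e^{-2}\ge\tfrac12m^2\e^{-5/2}\ge m_0^2\,\e^{-1/2}/128 .
\]
In all cases, therefore, $m_0\le\e r+\kappa/\e^2+12\e^{1/4}\sqrt w$ for large indices. Since $\kappa\le o(1)\sqrt w$ and $\e$ is arbitrary, the proof is complete.
\end{proof}

\section{The systolic inequality for almost round spheres}\label{s:3}

Fix a shortest closed geodesic $\gamma:\R/\ell\Z\to M$. It bounds two discs, which we call northern and southern. Proposition \ref{apriori} with $w=0$ gives
\begin{equation}\label{tubegamma}
\mu(N_r(\gamma))\le o(1)\,r\qquad\text{for all }r>0 .
\end{equation}
By Lemma \ref{digon}, for each fixed $d_0$ there is eventually no digon with one side on $\gamma$ and with sides of length at most $\pi-d_0$. By (S), on the other hand, every other geodesic meets $\gamma$ in each closed time interval of length $\pi$. Hence its consecutive crossings with $\gamma$ are separated by a time $\pi+o(1)$. It follows in particular that arcs of $\gamma$ of length at most $1$ are minimizing.

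Let $\A=(\R/\ell\Z)\times(-1,1)$, with the measure $d\omega=ds\,dy$ of total mass $2\ell$. For $v=(s,y)\in\A$, let $c_v$ be the geodesic that leaves $\gamma(s)$ into the northern disc, making the angle $\arccos y$ with $\gamma'(s)$. Let $\tau(v)=2\pi+o(1)$ be the time of its second return to $\gamma$. We call $c_v|_{[0,\tau(v)]}$ a \emph{lap}. It consists of a northern and a southern \emph{half-lap}. By Lemma \ref{coord}, each half-lap is embedded, and its endpoints are antipodal on $\gamma$ up to $o(1)$.

The lap ends at $\gamma(S)$, making the angle $\arccos Y$ with $\gamma'(S)$. We choose the real number $S$ so that
\[
\Delta(v)=S-s=o(1).
\]
The measure $\omega$ is the flux of the Liouville measure through $\A$. Hence the return map $(s,y)\mapsto(S,Y)$ is a diffeomorphism of $\A$ preserving $\omega$, and Santal\'o's formula \cite{Sa} reads
\begin{equation}\label{santalo}
\int_\A\tau\,d\omega=2\pi A .
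\end{equation}

For a second point $z=(s',y')\in\A$ we write $S',Y'$ for the corresponding quantities. Fix $a=1/100$, and let $Z_s=\{z\in\A:|s'-s|<a\}$, where $s'$ is represented by the real number closest to $s$. Define
\begin{align}
W(v)&=\tau(v)-\ell-Y\Delta(v),\label{W}\\
\Psi(s,Y)&=\frac12\int_{Z_s}\sgn(Y-Y')\,\big(\one_{\{s>S'\}}-\one_{\{s>s'\}}\big)\,d\omega(z).\label{Psi}
\end{align}
In \eqref{Psi}, $(s,Y)$ is an arbitrary point of $\A$. When the return map is monotone, $W$ is the generating function used in \cite{ABHS1}. In general $W$ is not a function of $(s,Y)$, whereas $\Psi$ always is. The two are compared in the next proposition, which we prove after drawing its consequences.

\begin{prop}\label{compare}
For large indices and every $v=(s,y)\in\A$,
\[
W(v)\ge0\qquad\text{and}\qquad\Psi(s,Y(v))\ge\tfrac12W(v).
\]
If $W(v)=0$, then $c_v$ is a closed geodesic of length $\ell$.
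\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
For fixed $z$, the integrand in \eqref{Psi} vanishes unless $s$ lies between $s'$ and $S'$. We have
\[
\int_{-1}^1\sgn(Y-Y')\,dY=-2Y',\qquad\int\big(\one_{\{s>S'\}}-\one_{\{s>s'\}}\big)\,ds=-\Delta(z).
\]
By Fubini's theorem, $\iint\Psi\,ds\,dY=\int_\A Y\Delta\,d\omega$. Combining this with \eqref{santalo} and \eqref{W}, we obtain the exact formula
\begin{equation}\label{exact}
2\pi A-2\ell^2=\int_\A W\,d\omega+\iint_\A\Psi(s,Y)\,ds\,dY .
\end{equation}
For fixed $s$, the function $y\mapsto Y(s,y)$ is continuous. It tends to $\pm1$ as $y\to\pm1$, because $c_v$ then converges to $\gamma$ or to its reverse. So it takes every value in $(-1,1)$, and Proposition \ref{compare} gives $\Psi\ge0$ everywhere. Therefore
\[
2\pi A-2\ell^2\ge\int_\A W\,d\omega\ge0 .
\]
If equality holds in \eqref{sys}, the continuous function $W$ vanishes identically. Then every geodesic is closed of length $\ell$, so the metric is Zoll. Conversely, for a Zoll metric each $c_v$ closes up at time $\ell=2\pi+o(1)$, which must be its second return to $\gamma$. Thus $\tau\equiv\ell$, and \eqref{santalo} gives $\ell^2=\pi A$.
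\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The area is continuous under Gromov--Hausdorff convergence to the unit sphere with a lower curvature bound \cite{Co2}. This reduces the first case to Theorem \ref{main}. For the second case we use the theorem of \cite{MS}: spheres with $K\ge1$ and $\ell\to2\pi$ converge, after pulling back by diffeomorphisms, to the round metric in $C^0$. Their areas therefore tend to $4\pi$, and Theorem \ref{main} applies again. It gives
\[
4\pi-A\le(4\pi^2-\ell^2)/\pi\le4(2\pi-\ell).
\]
Round spheres with radius increasing to $1$ show that the constant $4$ cannot be lowered.
\end{proof}

It remains to prove Proposition \ref{compare}. We fix $v$ and write $c=c_v|_{[0,\tau]}$ and $W=W(v)$. The first step is to close up the lap and apply the \emph{a priori} estimate.

\begin{lemma}[Closing a lap]\label{close}
We have $W\ge0$, and if $W=0$ then $c_v$ is a closed geodesic of length $\ell$. Moreover,
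\begin{equation}\label{tube}
\mu\big(N_r(c\cup\gamma)\big)\le o(1)\,\big(r+\sqrt W\big)\qquad\text{for all }r>0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $T=2\pi/3$. Let $P$ consist of $c|_{[0,\tau-T]}$ followed by a minimizing geodesic from $c(\tau-T)$ to $\gamma(s)$, and let $d$ be the length of this last side. By Lemma \ref{coord}, $P$ is admissible.

Apply (T) to the hinge at $\gamma(S)$ formed by the final arc of $c$ of length $T$ and the minimizing arc of $\gamma$ from $\gamma(S)$ to $\gamma(s)$. It gives
\[
\cos d\ge\cos T\cos\Delta+Y\sin T\sin\Delta .
\]
The right side exceeds $\cos(T-Y\Delta)$ by
\[
\cos T\,(\cos\Delta-\cos Y\Delta)+\sin T\,(Y\sin\Delta-\sin Y\Delta)=(1-Y^2)\big(\tfrac14\Delta^2+O(|\Delta|^3)\big).
\]
Hence $d\le T-Y\Delta-\frac15(1-Y^2)\Delta^2$. With $w=\len P-\ell$, this says that
\begin{equation}\label{Ww}
W\ge w+\tfrac15(1-Y^2)\Delta^2 .
\end{equation}
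Proposition \ref{apriori} now gives $W\ge0$. If $W=0$, then $w=0$ and both corners of $P$ vanish, so $P$ is a closed geodesic of length $\ell$ that contains an initial arc of $c_v$.

Let $p_1$ be the exterior angle of $P$ at $c(\tau-T)$. By (T), the points $c(\tau-T+t)$ with $0\le t\le\min(d,T)$ lie within distance $|p_1|\le o(1)\sqrt W$ of $P$. If $d<T$, the remaining points of the lap are the points $c(\tau-t)$ with
\[
t\le T-d=\tau-\len P\le W+|\Delta| .
\]
By (S) and \eqref{Ww}, their distance from $\gamma$ is at most $2t\sqrt{1-Y^2}\le7\sqrt W$. Thus $c\subset N_{7\sqrt W}(P\cup\gamma)$, and \eqref{tube} follows from \eqref{e:apriori} and \eqref{tubegamma}.
\end{proof}

We now count the crossings of $c$ with other laps. We discard the null set of $z$ for which the lap of $z$ lies on the geodesic $c_v$, passes through a point of $c\cap\gamma$, or has $Y'=Y$. All crossings are then transverse and off $\gamma$. For $z\in Z_s$, let $n(z)$ be the number of crossings between the two laps, and put
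\begin{equation}\label{n0}
n_0(z)=2+\sgn(Y-Y')\,\big(\one_{\{S>S'\}}-\one_{\{s>s'\}}\big).
\end{equation}
This is the number one expects. Two nearby laps normally cross twice. If they exchange their order on $\gamma$, they cross three times when they arrive diverging, and once when they arrive converging.

The numbers $n$ and $n_0$ have the same parity. Indeed, the two half-laps in a given disc cross an odd number of times exactly when their endpoints interlace. This happens exactly when their initial points and their final points are in the same order on $\gamma$. So $n$ is even exactly when $s-s'$ and $S-S'$ have the same sign.

\begin{lemma}[Unexpected crossings are shallow]\label{shallow}
There is $\rho=o(1)\sqrt W$ with the following properties, where a crossing is called \emph{shallow} if the sine of its angle is at most $\rho$.
\begin{enumerate}
\item Consider the crossings of $c$ with the lap of some $z\in Z_s$, or with a single half-lap of any geodesic. If two of them are consecutive along $c$ and separated by a time at most $0.8\pi$, then both are shallow.
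\item If $z\in Z_s$, $n(z)=3$ and $n_0(z)=1$, then one of the three crossings is shallow.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $z\in Z_s$ and $c(t)=c_z(t')$. The crossing belongs to the two half-laps in the same disc. Comparing its distances from the two initial points, by Lemma \ref{coord}, we find
\begin{equation}\label{times}
|t-t'|\le a+o(1).
\end{equation}

(1) The arc of the second geodesic between the two crossings has length at most $0.9\pi$. For a lap this follows from \eqref{times}, and for a half-lap it follows directly from Lemma \ref{coord}. Lemma \ref{digon} gives a digon $Q$ with larger angle $\alpha$ such that $\alpha\le C\mu(Q)$ and $Q\subset N_{2\alpha}(c^+)$. Here $c^+$ is the side on $c$, prolonged by $1/10$.

If $c^+$ extends beyond an end of the lap, then $Q$ lies in the disc containing the half-lap at that end, while the extension lies in the other disc. The extension is thus separated from $Q$ by $\gamma$. In every case, $Q\subset N_{2\alpha}(c\cup\gamma)$. By \eqref{tube},
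\begin{equation}\label{absorb}
\alpha\le o(1)\,(\alpha+\sqrt W),\qquad\text{and hence}\qquad\alpha\le o(1)\sqrt W .
\end{equation}

(2) By (1) we may assume that both gaps between the three crossings exceed $0.8\pi$. The last crossing $X$ then occurs after time $1.6\pi$. The arcs of the two laps that follow $X$ have length at most $0.4\pi+a+o(1)$ and do not meet again. Together with the short arc of $\gamma$ between $\gamma(S)$ and $\gamma(S')$, they bound a triangle $Q$ in the southern disc.

The part of the southern half-lap of $c$ that precedes $X$ starts outside $Q$. By \eqref{times} and our assumption on the gaps, it does not meet the sides of $Q$. It therefore stays outside $Q$, and the interior angle $\alpha$ at $X$ is less than $\pi$. By Lemma \ref{coord}, $Q$ lies within distance $2a$ of its side on $c$. So every point of $Q$ is joined to $X$ inside $Q$ by a path of length at most $0.45\pi$.

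Put $\Theta=\arccos Y$ and $\Theta'=\arccos Y'$. The condition $n_0=1$ implies $(S-S')(Y-Y')<0$. If $S<S'$, then $\Theta<\Theta'$, and the other two interior angles of $Q$ are $\pi-\Theta$ and $\Theta'$. Gauss--Bonnet gives
\[
\int_QK\,dA=\alpha+\Theta'-\Theta\ge\alpha .
\]
The case $S>S'$ is symmetric. Lemma \ref{convex} now yields
\[
\mu(Q)\ge\alpha\cos(0.45\pi)\ge\alpha/10,\qquad Q\subset N_{2\alpha}(c^+),
\]
where $c^+$ is again the side on $c$ prolonged by $1/10$. As in (1), $Q\subset N_{2\alpha}(c\cup\gamma)$, and \eqref{absorb} holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
In view of Lemma \ref{close}, only the bound for $\Psi$ remains. In each disc, the oriented half-laps are parametrized by $z\in\A$ and carry the measure $\omega$, which is invariant under reversal of orientation. Let $\#$ denote the number of crossings of a half-lap with $c$. By Crofton's formula \cite{Sa}, the crossing vectors along $c$ are distributed according to $|\sin\chi|\,d\chi\,dt$, where $\chi\in\R/2\pi\Z$ is the crossing angle. Summing over both discs, we get
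\begin{equation}\label{crofton}
\sum\int(\#-1)\,d\omega=4\tau-4\ell .
\end{equation}
For the same reason, the total measure of shallow crossings is at most
\begin{equation}\label{shmeasure}
\tau\int_{|\sin\chi|\le\rho}|\sin\chi|\,d\chi\le4\tau\rho^2=o(1)\,W .
\end{equation}

In each disc we divide the half-laps into three disjoint classes: halves of laps in $Z_s$, their reversals, and the rest. The first two classes contribute equally to \eqref{crofton}. Writing $R$ for the contribution of the rest, we have
\begin{equation}\label{split}
4(\tau-\ell)=2\int_{Z_s}(n_0-2)\,d\omega+2\int_{Z_s}(n-n_0)\,d\omega+R .
\end{equation}

To evaluate the first integral, write
\[
\one_{\{S>S'\}}-\one_{\{s>s'\}}=\big(\one_{\{S>S'\}}-\one_{\{s>S'\}}\big)+\big(\one_{\{s>S'\}}-\one_{\{s>s'\}}\big).
\]
Since the return map preserves $\omega$, the first bracket can be integrated in the variables $(S',Y')$. Its contribution is $\Delta\int_{-1}^1\sgn(Y-Y')\,dY'=2Y\Delta$. The second bracket contributes $2\Psi(s,Y)$ by definition. So \eqref{split} becomes
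\begin{equation}\label{WPsi}
4\big(W-\Psi(s,Y)\big)=2\int_{Z_s}(n-n_0)\,d\omega+R .
\end{equation}

We claim that $n-n_0$ is at most twice the number of shallow crossings. By parity, $n>n_0$ forces either $(n,n_0)=(3,1)$ or $n\ge4$. The first case is Lemma \ref{shallow}(2). In the second case, at most two of the $n-1$ gaps between consecutive crossings exceed $0.8\pi$. By Lemma \ref{shallow}(1) there are then at least $n-2$ shallow crossings, and $n-n_0\le n-1\le2(n-2)$. This proves the claim.

A half-lap in the third class has both endpoints at distance at least $a/2$ along $\gamma$ from $\gamma(s)$. Its endpoints therefore interlace with those of the half-lap of $c$ in the same disc, and $\#$ is odd. If $\#\ge3$, at most one gap exceeds $0.8\pi$, and there are at least $\#-1$ shallow crossings.

By \eqref{shmeasure}, the right side of \eqref{WPsi} is thus at most $o(1)W$. Hence $\Psi(s,Y)\ge(1-o(1))W\ge W/2$ for large indices.
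\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} A. Abbondandolo and G. Benedetti, \emph{On the local systolic optimality of Zoll contact forms}, Geom. Funct. Anal. 33 (2023).

\bibitem{ABE} A. Abbondandolo, G. Benedetti and O. Edtmair, \emph{Symplectic capacities of domains close to the ball and Banach--Mazur geodesics in the space of contact forms}, arXiv:2312.07363.

\bibitem{ABHS1} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{A systolic inequality for geodesic flows on the two-sphere}, Math. Ann. 367 (2017); arXiv:1410.7790.

\bibitem{ABHS2} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. 211 (2018).

\bibitem{ABHS3} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{Sharp systolic inequalities for Riemannian and Finsler spheres of revolution}, Trans. Amer. Math. Soc. 374 (2021).

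\bibitem{Ba} F. Balacheff, \emph{Sur la systole de la sph\`ere au voisinage de la m\'etrique standard}, Geom. Dedicata 121 (2006).

\bibitem{Bi} G. D. Birkhoff, \emph{Dynamical systems with two degrees of freedom}, Trans. Amer. Math. Soc. 18 (1917).

\bibitem{CE} J. Cheeger and D. G. Ebin, \emph{Comparison Theorems in Riemannian Geometry}, North-Holland, 1975.

\bibitem{Co1} T. H. Colding, \emph{Shape of manifolds with positive Ricci curvature}, Invent. Math. 124 (1996).

\bibitem{Co2} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

\bibitem{Cr} C. B. Croke, \emph{Area and the length of the shortest closed geodesic}, J. Differential Geom. 27 (1988).

\bibitem{GG} J.-M. Gambaudo and \'E. Ghys, \emph{Enlacements asymptotiques}, Topology 36 (1997).

\bibitem{GW} R. E. Greene and H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

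\bibitem{Ha} P. Hartman, \emph{Geodesic parallel coordinates in the large}, Amer. J. Math. 86 (1964).

\bibitem{MS} D. M\'aximo and H. Stufflebeam, \emph{Stability of convex spheres}, arXiv:2312.13995.

\bibitem{OSY} Y. Otsu, K. Shiohama and T. Yamaguchi, \emph{A new version of differentiable sphere theorem}, Invent. Math. 98 (1989).

\bibitem{Ro} R. Rotman, \emph{The length of a shortest closed geodesic and the area of a 2-dimensional sphere}, Proc. Amer. Math. Soc. 134 (2006).

\bibitem{Sa} L. A. Santal\'o, \emph{Integral Geometry and Geometric Probability}, Addison-Wesley, 1976.

\end{thebibliography}

\end{document}
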